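\documentclass{amsart}

\usepackage{amsfonts}
\usepackage{amssymb}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dev}{dev}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}
\newtheorem{thm}{Theorem}

\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}

\title[Residual finiteness of hyperbolic groups is undecidable]
{Residual Finiteness of Word Hyperbolic Groups is Undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We prove that no algorithm decides whether a torsion-free word hyperbolic group is residually finite.
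The main step is to realize the profinite completion of an arbitrary finitely presented group as a retract of the
profinite completion of a linear hyperbolic group.
\end{abstract}

\maketitle

\section{Introduction}
The finite quotients of a group $G$ are recorded by their inverse limit $\wh G$, the {\it profinite completion} of $G$.
A subset of $G$ is {\it separable} if it is closed in the topology pulled back from $\wh G$, and $G$ is
{\it residually finite} if $\{1\}$ is separable. By Mal'cev's theorem, finitely generated linear groups are residually
finite. A (word) hyperbolic group is {\it GFERF} if all of its quasiconvex subgroups are separable.

How can one tell whether a given hyperbolic group has properties of this kind? This question motivated the work of
D. Long \cite{Long}, G. Niblo and B. Williams \cite{Niblo-Wil} and A. Minasyan \cite{Min-engulf} on engulfing.
Minasyan proved, for instance, that a torsion-free hyperbolic group is GFERF as soon as each of its proper
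quasiconvex subgroups lies in a proper subgroup of finite index. A geometric criterion came later: by the theorems
of I. Agol \cite{Agol} and of F. Haglund and D. Wise \cite{Hag-Wise}, cubulated hyperbolic groups are linear and GFERF.

Until recently it was conceivable that every hyperbolic group is residually finite, and hence GFERF \cite{AGM}, so that
there would be nothing to decide. The two results closest to ours are the following.

\vspace{.3cm}
\noindent {\bf Theorem A.} (OpenAI \cite{OpenAI}; see also \cite{San-Thom}) {\it There is a torsion-free hyperbolic
group which is not residually finite.}

\vspace{.3cm}
\noindent {\bf Theorem B.} (M. Bridson and H. Wilton \cite[\S 9]{Brid-Wil}) {\it If some hyperbolic group is not
residually finite, then no algorithm decides whether a hyperbolic group has a non-trivial finite quotient.}

\vspace{.3cm}
These theorems leave open the recognition of residual finiteness itself. The Adian--Rabin theorem does not apply to
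hyperbolic groups, for which even the isomorphism problem is solvable \cite{Dah-Gui}. The usual substitute is the Rips
construction \cite{Rips}, which maps a hyperbolic group onto a prescribed finitely presented group $Q$.
Its classical form gives residually finite groups for every $Q$. The form whose kernel has no non-trivial finite
quotients gives residually finite groups for no $Q$. In this paper we construct hyperbolic groups whose
residual finiteness does depend on the input. The next two theorems are proved in Section \ref{sec:undec}.

\begin{thm}\label{thm:rf} There is a recursive sequence of finite presentations of torsion-free hyperbolic groups
$D_1,D_2,\dots$ such that
\begin{itemize}
\item each $D_n$ is either linear over $\C$ or not residually finite;
\item the set $\{n \in \N \mid D_n \mbox{ is residually finite}\}$ is recursively enumerable but not recursive.
\end{itemize}
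In particular, no algorithm decides, given a finite presentation of a torsion-free hyperbolic group, whether this group is
residually finite.
\end{thm}

It follows that the presentations of non-residually finite hyperbolic groups cannot be recursively enumerated. In other
words, no system of finite, mechanically checkable obstructions accounts for all failures of residual finiteness among
hyperbolic groups.

Separability of quasiconvex subgroups is undecidable already inside one linear group.

\begin{thm}\label{thm:sep} There exist a torsion-free hyperbolic group $G$, linear over $\C$, and a recursive sequence
of finite subsets of $G$ generating quasiconvex subgroups $H_1,H_2,\dots$, such that the set
$\{n \in \N \mid H_n \mbox{ is separable in } G\}$ is not recursive.
\end{thm}

Both theorems come from a construction which, like that of Rips, maps a hyperbolic group $G$ onto any finitely presented
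group $Q$. Such a map cannot split in general, as $Q$ may contain $\Z^2$. Ours splits after profinite completion.
(We do not require its kernel to be finitely generated.)

\begin{thm}\label{thm:split} There is an algorithm which, given a finite presentation of a group $Q$, produces a finite
presentation of a torsion-free hyperbolic group $G$ and an epimorphism $\pi:G \to Q$ such that
\begin{itemize}
\item $G$ is isomorphic to a convex cocompact subgroup of $\SU(n,1)$ for some $n$;
\item the induced map $\wh\pi:\wh G \to \wh Q$ has a continuous homomorphic section.
\end{itemize}
\end{thm}

\begin{cor}\label{cor:torsion} Every finitely presented residually finite group embeds in the profinite completion of a
torsion-free linear hyperbolic group.
\end{cor}

Thus such a completion may contain any finite group, or $\wh\Z^n$ for any $n$. By contrast, H. Wilton and P. Zalesskii
\cite{Wil-Zal} showed that the completion of a cubulated hyperbolic group never contains $\wh\Z^2$.

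In a GFERF group all products of quasiconvex subgroups are separable \cite{Min-prod}. Wise
\cite[Problem 3.11]{Wise} asked whether, in a residually finite hyperbolic group, the product of two {\it separable}
quasiconvex subgroups must be separable. One of the simplest cases of our construction shows that the answer is negative.

\begin{cor}\label{cor:coset} There is a torsion-free linear hyperbolic group with separable malnormal quasiconvex
subgroups $H$ and $H'$ such that $HH'$ is not separable.
\end{cor}

Let us outline the argument. We find a compact complex hyperbolic surface $Z$ containing a triangle whose sides are
totally geodesic complex curves. No loop going once around this triangle is contractible in $Z$, but some
{\it profinite} loop going once around it is. Given a simplicial $2$-complex $Y$ with $\pi_1(Y)=Q$, we replace its triangles by copies
of $Z$ and its edges by copies of the curves. The fundamental group $G$ of the resulting space is convex cocompact, while
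the profinite paths along the edges satisfy all the relations of $Q$.

The surface $Z$ is obtained by means of Galois conjugation. That conjugation can change the fundamental group of a variety
without changing its profinite completion was discovered by J.-P. Serre \cite{Serre}. For locally symmetric varieties
this was studied by J. Milne and J. Suh \cite{Mil-Suh}, and for ball quotients by M. Stover \cite{Stover}. Replacing
simplices by a fixed block is the idea of M. Gromov's hyperbolization \cite{Gromov}. We separate totally geodesic
subspaces by congruence conditions in the manner of J. Millson \cite{Millson}, and the proof of convex cocompactness
follows the pattern of the combination theorems in \cite{Gitik} and \cite{Bak-Coop}. The use of doubles to pass from
non-separable subgroups to non-residually finite hyperbolic groups is taken from \cite{Min-prod}. Theorem A is not used.
We do not settle whether the GFERF property is recognizable.

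\section{Preliminaries}
We refer to \cite{Brid-Haef} for hyperbolic groups, CAT$(-1)$ spaces and complex hyperbolic geometry. A finitely generated
subgroup of a hyperbolic group is quasiconvex exactly when it is undistorted. Cyclic subgroups are undistorted, and in a
torsion-free hyperbolic group the centralizer of each non-trivial element is cyclic. A finitely generated subgroup of
$\SU(n,1)$ is {\it convex cocompact} if its orbit maps to complex hyperbolic space are quasiisometric embeddings. Such a
subgroup is hyperbolic.

\begin{lemma}\label{lem:local} {\rm (\cite[Ch. 3, Thm. 1.4]{CDP})} For each $\lambda \ge 1$ there are $R>0$ and
$\lambda' \ge 1$ with the following property. Let $\beta$ be a $1$-Lipschitz map from $[0,l]$ to a {\rm CAT}$(-1)$ space, such
that $d(\beta(\tau),\beta(\tau')) \ge |\tau-\tau'|/\lambda$ whenever $|\tau-\tau'| \le R$. Then
$d(\beta(0),\beta(l)) \ge l/\lambda'$.
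\end{lemma}

This is the local-to-global principle for quasigeodesics. Its usual conclusion is
$d(\beta(0),\beta(l)) \ge l/\lambda_1-c_1$. To remove the additive constant, enlarge $R$ so that $R \ge 2\lambda_1c_1$ and
put $\lambda'=\max\{\lambda,2\lambda_1\}$.

A subgroup $H \le G$ is {\it malnormal} if $H \cap gHg^{-1}=\{1\}$ for all $g \in G \setminus H$. The {\it double}
$G*_HG$ is the amalgam of two copies of $G$ along the identity map of $H$.

\begin{lemma}\label{lem:double} Let $H$ be a subgroup of a group $G$.

{\rm (a) (\cite{Bes-Fei}, \cite[Thm. 2]{Khar-Myas})} If $G$ is torsion-free and hyperbolic, and $H$ is malnormal and
quasiconvex, then $G*_HG$ is torsion-free and hyperbolic.

{\rm (b) (\cite{Long-Niblo})} If $G*_HG$ is residually finite, then $H$ is separable in $G$.
\end{lemma}

Part (b) holds because $H$ is the set on which the two inclusions of $G$ into the double agree.
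Our source of undecidability is a theorem of A. Slobodsko\u{\i}.

\begin{lemma}\label{lem:slob} {\rm (\cite{Slob}; see \cite[Thm. 2.1]{Brid-Wil})} There is a finitely presented group $Q_0$
such that the set of reduced words in its generators which are non-trivial in some finite quotient of $Q_0$ is recursively
enumerable but not recursive.
\end{lemma}

We also need G. Faltings' solution of the Mordell conjecture, in the following form.

\begin{lemma}\label{lem:faltings} {\rm (\cite{Faltings})} A smooth projective curve of genus at least $2$ has only finitely
many rational points over any finitely generated field of characteristic zero.
\end{lemma}

Finally, we recall how field automorphisms act on covers (see \cite[Exp. V and XII]{SGA1}). Let $\Omega$ be a complex
ball, let $\Lambda$ be a cocompact lattice acting freely and holomorphically on it, and put $X=\Lambda\backslash\Omega$.
Then $X$ and its finite covers are smooth projective varieties, and holomorphic maps between such varieties are algebraic.
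The inverse limit of the varieties $\Lambda'\backslash\Omega$, over all finite index subgroups $\Lambda' \le \Lambda$, is
a connected scheme $\wh X$, the {\it universal pro-\'etale cover} of $X$. Its deck group is $\wh\Lambda$, and this group
acts simply transitively on the fibre over each closed point. Every $y \in \Omega$ defines a closed point of $\wh X$, which we again denote by $y$.

Suppose that $X$ is defined over a subfield $F \subset \C$, and let $\sigma \in \Aut(\C/F)$. Then $\sigma$ induces an
automorphism of the scheme $X$ (not a $\C$-linear one), which acts on closed points by applying $\sigma$ to their
coordinates. If the image of $y \in \Omega$ in $X$ is $F$-rational, this automorphism has a unique lift to an automorphism
of $\wh X$ fixing $y$. We denote this lift by $\sigma_y$. If $y'$ is another such point, then $\sigma_y\sigma_{y'}^{-1}$ covers
the identity of $X$, so it belongs to $\wh\Lambda$.

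\begin{remark}\label{rem:functor} Let $X'=\Lambda'\backslash\Omega'$ be a second such variety defined over $F$, and let
$\phi:\Omega \to \Omega'$ be a holomorphic map covering a morphism $X \to X'$ defined over $F$. Then the induced morphism
$\phi:\wh X \to \wh X'$ satisfies $\phi\circ\sigma_y=\sigma_{\phi(y)}\circ\phi$. Indeed, the two sides lift the same
morphism $\wh X \to X'$ and agree at $y$, and $\wh X$ is connected.
\end{remark}

\section{Auxiliary Facts}\label{sec:aux}
We begin with a criterion for linearity of a double. The use of a transcendental parameter in its proof goes back
to P. Shalen \cite{Shalen}.

\begin{lemma}\label{lem:linear} Let $G$ be a finitely generated group which is linear over $\C$, and let
$H \le G_0 \le G$ with $|G:G_0|<\infty$. Suppose that $G_0*_HG_0$ has a faithful finite-dimensional complex representation whose image contains no
non-trivial unipotent elements. Then $G*_HG$ is linear over $\C$.
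\end{lemma}

\begin{proof} Let $d$ be the dimension of the given representation, and let $\rho_1,\rho_2$ be its restrictions to the two
copies of $G_0$. Let $\psi_0$ be the characteristic function of $G \setminus G_0$. For $1 \le j \le d$ define
$\psi_j:G \to \C$ by
$$\psi_j(g)=\tr\bigl((\rho_1(g)\rho_2(g)^{-1})^j\bigr)-d ~\mbox{ if } g \in G_0, \qquad \psi_j(g)=0 ~\mbox{ otherwise.}$$
Each of these functions is constant on the double cosets $HgH$. Each is a matrix coefficient of a finite-dimensional
representation of $G$, obtained by induction from $G_0$. They vanish simultaneously at $g$ if and only if $g \in G_0$ and
$\rho_1(g)\rho_2(g)^{-1}$ is unipotent, that is, if and only if $g \in H$. As $G$ is countable, some linear combination
$\psi$ of $\psi_0,\dots,\psi_d$ has zero set exactly $H$.

Let $W$ be the finite-dimensional space spanned by the right translates of $\psi$, with the action $(g\xi)(x)=\xi(xg)$.
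Define an operator $N$ on $W$ by $N\xi=\xi(1)\psi$. All functions in $W$ are left $H$-invariant and $\psi$ is right
$H$-invariant, so $N$ commutes with $H$. Moreover,
$$NgN=\psi(g)N ~\mbox{ for all } g \in G,$$
and in particular $N^2=0$. Add to $W$ a faithful representation of $G$, and extend $N$ by zero.

For $x \in \C$ put $T=1+xN$, so that $T^{-1}=1-xN$. Represent $G*_HG$ by $g \mapsto g$ on the first factor and by
$g \mapsto TgT^{-1}$ on the second. The first factor acts faithfully. An element outside it acts as
$$g_0Tg_1T^{-1}g_2 \cdots Tg_{2l-1}T^{-1}g_{2l}, \qquad l \ge 1, \quad g_1,\dots,g_{2l-1} \notin H.$$
This is a polynomial in $x$ in which $x^{2l}$ has the non-zero coefficient
$\pm\psi(g_1)\cdots\psi(g_{2l-1})\,g_0Ng_{2l}$. Hence the representation is faithful for all but countably many $x$.
\end{proof}

Now we set up the geometry. Put $c=1+\sqrt2$. For a finite non-empty set $I$, let $V_I$ be the complex vector space with
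basis $\{e_v \mid v \in I\}$ and the Hermitian form
$$\langle e_v,e_v\rangle=-1, \qquad \langle e_u,e_v\rangle=-c ~\mbox{ for } u \ne v.$$
The eigenvalues of its Gram matrix are $c-1=\sqrt2$, with multiplicity $|I|-1$, and $-1-(|I|-1)c$. So the signature is
$(|I|-1,1)$. The negative lines in $V_I$ form a complex hyperbolic space $B_I$. We represent its points by vectors with
$\langle x,x\rangle=-1$ and use the metric $\cosh d(x,y)=|\langle x,y\rangle|$, which is CAT$(-1)$. Let $p_v \in B_I$ be the
point represented by $e_v$.

If $\emptyset \ne s \subseteq I$, then $B_s$ is a totally geodesic subspace of $B_I$, the form is positive definite on
$V_s^\perp$, and
\begin{equation}\label{eq:sinh}
\sinh d(x,B_s)=\|\mbox{the component of $x$ in $V_s^\perp$}\|.
\end{equation}
Clearly $B_s \cap B_t=B_{s \cap t}$. We regard $\SU(V_s)$ as the subgroup of $\SU(V_I)$ acting trivially on $V_s^\perp$.

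\begin{lemma}\label{lem:angle} There is a constant $\kappa \ge 1$, independent of $I$, such that for all subsets
$s,t \subseteq I$ with $|s|,|t| \le 3$ and $s \cap t \ne \emptyset$, and for all $x \in B_s$,
$$d(x,B_{s \cap t}) \le \kappa\, d(x,B_t).$$
\end{lemma}

\begin{proof} The orthogonal projection $V_s \cap V_{s \cap t}^\perp \to V_t^\perp$ is injective, since
$V_s \cap V_t=V_{s \cap t}$. So it shrinks norms by a factor of at most some $\kappa \ge 1$. By \eqref{eq:sinh},
$$\sinh d(x,B_{s \cap t}) \le \kappa\sinh d(x,B_t) \le \sinh\bigl(\kappa\, d(x,B_t)\bigr).$$
Everything here takes place in $V_{s \cup t}$, so up to isometry there are only finitely many cases, and one $\kappa$ serves
for all of them.
\end{proof}

Write $V=V_{\{0,1,2\}}$ and $B=B_{\{0,1,2\}}$, and abbreviate $B_{\{i,j\}}$ to $B_{ij}$. Whenever the letters $i,j,k$ appear
together, $\{i,j,k\}=\{0,1,2\}$. The three discs $B_{ij}$ form a triangle in $B$ with vertices $p_0,p_1,p_2$.

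Let $K=\Q(\sqrt2,\sqrt{-1})$ and let $\cO$ be its ring of integers. Let $n_0,n_1,n_2$ be the basis of $V$ dual to
$e_0,e_1,e_2$, so that $n_k$ spans $V_{\{i,j\}}^\perp$, and put $L=\cO n_0 \oplus \cO n_1 \oplus \cO n_2$. Inverting the Gram
matrix, one finds that the rescaled form $h=(c-1)(1+2c)\langle\cdot,\cdot\rangle$ satisfies
$$h(n_i,n_i)=1+c, \qquad h(n_i,n_j)=-c ~\mbox{ for } i \ne j.$$
The value of $c$ was chosen for two reasons. First, the $h$-Gram matrix of any two of the vectors $n_i$ has determinant
$1+2c=3+2\sqrt2$, a unit of $\cO$. Second, the substitution $\sqrt2 \mapsto -\sqrt2$ makes the form on $V$ definite, as the
eigenvalues $\sqrt2$ and $-(3+2\sqrt2)$ both become negative. In particular, $L$ contains no non-zero isotropic vector.

For $m \in \N$ set
$$\Gamma(m)=\{g \in \SU(V) \mid (g-1)L \subseteq mL\}, \qquad S_{ij}(m)=\{g \in \Gamma(m) \mid gn_k=n_k\},$$
and let $\Gamma=\Gamma(3)$, $S_{ij}=S_{ij}(3)$. These groups are torsion-free by Minkowski's lemma. Since the conjugate form
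is definite, $\Gamma$ is a cocompact lattice in $\SU(V)$ and $S_{ij}$ is a cocompact lattice in $\SU(V_{\{i,j\}})$
\cite{Bor-HC}. They act freely on $B$ and $B_{ij}$ respectively. From now on all levels $m$ are multiples of $3$.

\begin{lemma}\label{lem:congr} For every $R>0$ there is $m_0$ such that the following holds for all $m \ge m_0$ and
$g \in \Gamma(m)$.

{\rm (a)} If some point of $B_{ij}$ is within distance $R$ of $gB_{ij}$, then $g \in S_{ij}(m)$.

{\rm (b)} If some point of $B_{ij}$ is within distance $R$ of $gB_{ik}$, then $g \in S_{ij}(m)S_{ik}(m)$.
\end{lemma}

\begin{proof} Put $n=n_k$, and put $n'=n_k$ in case (a) and $n'=n_j$ in case (b). Let $x \in B_{ij}$ be the given point. By
\eqref{eq:sinh}, $|\langle x,gn'\rangle| \le \|n'\|\sinh R$, so the component of $gn'$ in the positive definite space
$x^\perp$ has norm at most $\|n'\|\cosh R$. As $n \in x^\perp$, we get $|h(n,gn')| \le (1+c)\cosh R$.

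Consider the number $h(n,gn')-h(n,n') \in m\cO$. We have just bounded it, independently of $g$ and $m$, under the two
embeddings of $K$ which fix $\sqrt2$. Under the other two embeddings it is bounded by the Cauchy--Schwarz inequality, because
there the form is definite and the conjugate of $g$ is unitary. But a non-zero element of $m\cO$ has norm at least $m^4$. So for large $m$,
$$h(n,gn')=h(n,n').$$
In case (a) this gives $h(gn-n,gn-n)=0$, and hence $gn=n$.

In case (b) the pairs $(n,n')$ and $(n,gn')$ have the same non-degenerate Gram matrix. By Witt's theorem there is an
isometry $a$ of $V$, defined over $K$, with $an=n$ and $an'=gn'$. After rescaling $a$ on the line orthogonal to $n$ and $n'$,
we may assume that $\det a=1$. We claim that $a \in \Gamma(m)$. Since $gn' \in n'+mL$, it is enough to check that $an_i \in n_i+mL$.

The Gram matrix of $(n,gn')$ is invertible over $\cO$. Therefore $L$ is the direct sum of $\cO n \oplus \cO gn'$ and its orthogonal
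complement in $L$. It follows that the linear isomorphism
$$\Phi:V \to \C^3, \qquad \Phi(y)=\bigl(h(y,n),\,h(y,gn'),\,\det(y,n,gn')\bigr),$$
where the determinant is taken in the basis $n_0,n_1,n_2$, maps $L$ onto $\cO^3$. Now
$$\Phi(an_i)=\bigl(h(n_i,n),\,h(n_i,n'),\,\det(n_i,n,n')\bigr) \in \Phi(n_i)+m\cO^3,$$
which proves the claim. Thus $a \in S_{ij}(m)$, and $a^{-1}g$ fixes $n_j$, so it lies in $S_{ik}(m)$.
\end{proof}

Reduction modulo $m$, in the basis $n_0,n_1,n_2$, extends to homomorphisms from $\wh\Gamma$ and $\wh S_{ij}$ to
$\SL_3(\cO/m\cO)$. So it makes sense to speak of congruences between profinite elements. The next lemma is the only place
where algebraic geometry is used. The point of (i) is that it holds in the full profinite completion, and not merely
modulo every $m$.

\begin{lemma}\label{lem:galois} There exist elements $f_{ij} \in \wh S_{ij}$, $0 \le i<j \le 2$, such that

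{\rm (i)} their images in $\wh\Gamma$ satisfy $f_{01}f_{12}=f_{02}$;

{\rm (ii)} no element of $\Gamma$ is congruent to $f_{01}$ modulo every $m$.
\end{lemma}

\begin{proof} Put $X=\Gamma\backslash B$ and $C_{ij}=S_{ij}\backslash B_{ij}$, and write $S=S_{01}$, $C=C_{01}$. The curve
$C$ has genus at least $2$.

Let $r$ be the isometry of $V$ which multiplies $e_0$ by $(3+4\sqrt{-1})/5$ and is the identity on $e_0^\perp$. It fixes
$n_2$, and it acts on $B_{01}$ as a rotation of infinite order about $p_0$. Its matrix has entries in $K$. Clearing
denominators, we see that for each $l \in \Z$ there is $m$ with
\begin{equation}\label{eq:comm} r^lS_{01}(m)r^{-l} \le S. \end{equation}
So $C'=(S \cap r^{-1}Sr)\backslash B_{01}$ is a compact curve with two finite coverings $C' \to C$, induced by the identity
and by $r$. We use the first to identify $\wh C'$ with $\wh C$. The second then gives an automorphism $r$ of $\wh C$.

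Choose a finitely generated field $F \subset \C$ over which the following are all defined: the varieties $X$, $C_{ij}$,
$C'$; the maps $C_{ij} \to X$; the two maps $C' \to C$; the images of $p_i$ and $p_j$ in $C_{ij}$; and the image of $p_0$ in
$C'$. For $\sigma \in \Aut(\C/F)$, use the lifts of $\sigma$ to $\wh C_{ij}$ to define
$$f_{ij}(\sigma)=\sigma_{p_i}\sigma_{p_j}^{-1} \in \wh S_{ij}.$$
By Remark \ref{rem:functor}, the image of $f_{ij}(\sigma)$ in $\wh\Gamma$ is given by the same formula, with the lifts taken
on $\wh X$. Hence (i) holds for every $\sigma$. It remains to find $\sigma$ for which (ii) holds.

For $l \ge 0$ let $y_l \in C$ be the image of $r^lp_1$. The point $y_0$ is $F$-rational, and $y_l,y_{l+1}$ are the two images
of one point of $C'$. By induction, every $y_l$ is defined over the algebraic closure $\bar F$ of $F$ in $\C$. The points $r^lp_1$
are distinct and lie on a circle, and the map $B_{01} \to C$ is finite-to-one on compact sets. So the set
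$\{y_l \mid l \ge 0\}$ is infinite. By Lemma \ref{lem:faltings}, its pointwise stabilizer $E$ in $\Gal(\bar F/F)$ has infinite
index. Being closed, $E$ has Haar measure zero.

Suppose that $f_{01}(\sigma)$ is congruent to some $g \in \Gamma$ modulo every $m$. Then $gn_2=n_2$, so $g \in S$. Remark
\ref{rem:functor}, applied to both maps $C' \to C$, shows that $\sigma_{p_0}$ commutes with $r$ on $\wh C$. Since
$\sigma_{p_1}$ fixes $p_1$, we obtain
$$\sigma_{p_0}(r^lp_1)=r^l\sigma_{p_0}(p_1)=r^lf_{01}(\sigma)p_1.$$
The points $f_{01}(\sigma)p_1$ and $gp_1$ have the same image in each curve $S_{01}(m)\backslash B_{01}$. By \eqref{eq:comm},
their translates by $r^l$ have the same image in $C$. Thus, for every $l$,
$$\sigma(y_l)=\mbox{ the image of $r^lgp_1$ in $C$}.$$
So $g$ determines the coset of $E$ which contains $\sigma|_{\bar F}$.

There are only countably many $g$, and countably many cosets of $E$ do not cover $\Gal(\bar F/F)$. Take an element outside
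all the cosets which arise in this way, and extend it to an automorphism $\sigma$ of $\C$. Then the elements $f_{ij}=f_{ij}(\sigma)$ satisfy (ii).
\end{proof}

\section{Complexes of ball quotients}\label{sec:complex}
In this section we construct the block $Z$ and prove that any complex built from it has a convex cocompact fundamental
group.

The following choices are made once and for all. Put $\lambda=2\kappa+1$, where $\kappa$ comes from Lemma \ref{lem:angle}, and
take $R$ and $\lambda'$ from Lemma \ref{lem:local}. Fix elements $f_{ij}$ as in Lemma \ref{lem:galois}. Only finitely many
$g \in \Gamma$ satisfy $d(p_0,gp_1) \le \lambda R$. So we can choose a level $m$ for which Lemma \ref{lem:congr} holds and
\begin{equation}\label{eq:far}
d(p_0,gp_1)>\lambda R ~\mbox{ for all } g \in \Gamma \mbox{ with } g \equiv f_{01} \pmod m.
\end{equation}
Put $\Delta=\Gamma(m)$ and $\Delta_{ij}=S_{ij}(m)$. For $i<j$ pick $a_{ij} \in S_{ij}$ congruent to $f_{ij}$ modulo $m$, and set
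$a_{ji}=a_{ij}^{-1}$, $a_{ii}=1$. By Lemma \ref{lem:galois}(i), $a_{01}a_{12} \in \Delta a_{02}$.

Define
$$Z=\Delta\backslash B, \qquad q_i:B \to Z, \quad q_i(x)=\Delta a_{0i}x.$$
Since $\Delta$ is normal in $\Gamma$, each $q_i$ is a universal covering with deck group $\Delta$, and
\begin{equation}\label{eq:charts} q_j=q_i \circ g ~\mbox{ for every } g \in \Delta a_{ij}. \end{equation}
The {\it vertices} of $Z$ are the points $z_i=q_i(p_i)$, and its {\it sides} are the curves
$Z_{ij}=q_i(B_{ij})=q_j(B_{ij})$. By Lemma \ref{lem:congr}(a), $Z_{ij}$ is an embedded copy of
$\Delta_{ij}\backslash B_{ij}$. By Lemma \ref{lem:congr}(b), $Z_{ij} \cap Z_{ik}=\{z_i\}$. For $s \subseteq \{0,1,2\}$ we
write $Z_s$ for the empty set, the vertex, the side or the whole of $Z$, according as $|s|$ is $0$, $1$, $2$ or $3$.

\begin{lemma}\label{lem:short} Let $\alpha$ be a path in $Z$ of length at most $R$. Then there are an index $i$ and a path
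$\alpha'$ in $B$ with $q_i\alpha'=\alpha$, such that $\alpha$ misses $Z_{jk}$ and
$$\alpha(\tau) \in Z_s ~\Longrightarrow~ \alpha'(\tau) \in B_s \qquad \mbox{whenever } i \in s \subseteq \{0,1,2\}.$$
\end{lemma}

\begin{proof} Fix any $i$ and lift $\alpha$ through $q_i$. By Lemma \ref{lem:congr}(a), the lift meets at most one
$\Delta$-translate of $B_{ij}$ and at most one of $B_{ik}$. If it meets one of each, then by Lemma \ref{lem:congr}(b) they
are the translates of $B_{ij}$ and $B_{ik}$ by the same element of $\Delta$. So there is a lift $\alpha'$ which meets no
translates of $B_{ij}$ and $B_{ik}$ other than these two discs. As $B_{ij} \cap B_{ik}=\{p_i\}$, this lift satisfies the
displayed implication. Moreover, if $\alpha$ meets both $Z_{ij}$ and $Z_{ik}$, then by Lemma \ref{lem:angle} it passes
within distance $\kappa R$ of $z_i$.

It remains to show that $\alpha$ misses one of the three sides. If not, then $\alpha$ passes within $\kappa R$ of both
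$z_0$ and $z_1$, so $d(z_0,z_1) \le (2\kappa+1)R=\lambda R$. Since $q_0^{-1}(z_1)=\Delta a_{01}p_1$, this contradicts
\eqref{eq:far}.
\end{proof}

Applied to constant paths, the lemma shows that the three sides have no common point. Hence $Z_s \cap Z_t=Z_{s \cap t}$ for
all $s,t \subseteq \{0,1,2\}$.

\begin{remark}\label{rem:paths} Let $\gamma$ be a path in $Z$ from $z_i$ to $z_j$, where possibly $i=j$. Its $q_i$-lift
starting at $p_i$ ends at $gp_j$ for a unique $g \in \Delta a_{ij}$. Put $\rho(\gamma)=g$. Then $\rho$ identifies the set of
homotopy classes of such paths with $\Delta a_{ij}$, and \eqref{eq:charts} gives
$\rho(\gamma\gamma')=\rho(\gamma)\rho(\gamma')$. Similarly, for $i \ne j$, the map $\rho$ identifies the homotopy classes of paths from $z_i$ to
$z_j$ in $Z_{ij}$ with $\Delta_{ij}a_{ij}$, and those of loops in $Z_{ij}$ at either vertex with $\Delta_{ij}$. In particular,
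$\rho$ sends paths in $Z_{ij}$ into $\SU(V_{\{i,j\}})$.
\end{remark}

A {\it coloured complex} is a finite connected simplicial complex $Y$ together with a map $\chi$ from its vertices to
$\{0,1,2\}$ which is injective on each simplex. For example, the barycentric subdivision of a finite connected simplicial
$2$-complex is coloured by dimension. We identify simplices with their vertex sets.

For each simplex $s$ of $Y$ take a copy $Z_s$ of $Z_{\chi(s)}$, and for $t \subset s$ glue $Z_t$ into $Z_s$ by the inclusion
$Z_{\chi(t)} \subset Z_{\chi(s)}$. Call the resulting space $Z(Y)$. The {\it pieces} $Z_s$ are embedded in it and satisfy
$Z_s \cap Z_t=Z_{s \cap t}$. There is a folding map $\varphi:Z(Y) \to Z$, which identifies each $Z_s$ with $Z_{\chi(s)}$. Let $z_v$
be the point corresponding to a vertex $v$. Choose a base vertex $o$ and put
$$G(Y)=\pi_1(Z(Y),z_o).$$

\begin{remark}\label{rem:comput} Fix a triangulation of $Z$ in which the sides and vertices are subcomplexes. It is a finite
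object which does not depend on $Y$, so it can be built into an algorithm. It makes $Z(Y)$ a finite cell complex computable
from $Y$. Thus one can compute a finite presentation of $G(Y)$, and also the homomorphism $G(Y') \to G(Y)$ induced by any based,
colour-preserving simplicial map $Y' \to Y$.
\end{remark}

Write $V_Y$ and $B_Y$ for the spaces $V_I$ and $B_I$ in which $I$ is the vertex set of $Y$. The colouring identifies $V_s$ with
$V_{\chi(s)}$ for each simplex $s$. So Remark \ref{rem:paths} assigns an element of $\SU(V_s) \le \SU(V_Y)$ to each path in
$Z_s$ between vertices. These assignments agree on intersections of pieces, by the last sentence of that remark. By van
Kampen's theorem they extend to a homomorphism $\rho$ from the fundamental groupoid of $Z(Y)$ on the set $\{z_v\}$ to
$\SU(V_Y)$. In particular we get a representation
$$\rho_Y:G(Y) \to \SU(V_Y).$$

\begin{thm}\label{thm:convex} For every coloured complex $Y$ the representation $\rho_Y$ is faithful and has convex cocompact
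image. The group $G(Y)$ is torsion-free and hyperbolic, and $\rho_Y(G(Y))$ contains no non-trivial unipotent elements.
\end{thm}

\begin{proof} The Riemannian metrics on the pieces induce length metrics on $Z(Y)$ and on its universal cover $\wt Z$. The
space $\wt Z$ is proper and geodesic, and $G(Y)$ acts on it freely, properly and cocompactly. The map $\varphi$ is $1$-Lipschitz.

{\bf Step 1: the developing map.} A point $x \in \wt Z$ is a homotopy class of paths starting at $z_o$. Represent it as
$\gamma\alpha$, where $\gamma$ ends at some $z_v$ and $\alpha$ lies in a piece $Z_s$ with $v \in s$. Lift $\alpha$ through
$q_{\chi(v)}:B_s \to Z_s$ to a path starting at $p_v$, and let $\alpha_+ \in B_s$ be its endpoint. Put
$$\dev(x)=\rho(\gamma)\alpha_+ \in B_Y.$$
To see that this is well defined, let $Z_t$ be the smallest piece containing the endpoint of $\alpha$. Fix $u \in t$ and a path
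$\alpha_1$ in $Z_t$ from $z_u$ to this endpoint. Then $t \subseteq s$, and \eqref{eq:charts} gives
$\alpha_+=\rho(\alpha\alpha_1^{-1})(\alpha_1)_+$. So $\dev(x)=\rho(\gamma\alpha\alpha_1^{-1})(\alpha_1)_+$, which does not depend
on the representation of $x$ as $\gamma\alpha$.

The map $\dev:\wt Z \to B_Y$ is $\rho_Y$-equivariant. It preserves the lengths of smooth paths lying over a single piece, so it
is $1$-Lipschitz.

{\bf Step 2: a local estimate.} We claim that
\begin{equation}\label{eq:local} d(x,y) \le \lambda\, d(\dev x,\dev y) ~\mbox{ whenever } d(x,y) \le R. \end{equation}
Let $\wt\alpha$ be a geodesic from $x$ to $y$, and let $\alpha$ be its projection to $Z(Y)$. Apply Lemma \ref{lem:short} to
$\varphi\alpha$, obtaining a colour $i$ and a path $\alpha'$ in $B$.

For each vertex $v$ of colour $i$ consider the closed set $\bigcup_{s \ni v}Z_s$. A point of $Z(Y)$ outside
$\varphi^{-1}(Z_{jk})$ lies in exactly one of these sets. Since $\varphi\alpha$ misses $Z_{jk}$, the path $\alpha$ stays in the
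set belonging to a single vertex $v$. Put
$$\Sigma=\bigcup_{s \ni v}B_s \subseteq B_Y.$$
The maps $q_i:B_s \to Z_s$ fit together to a continuous map $q:\Sigma \to Z(Y)$.

On the closed set of times $\tau$ with $\alpha(\tau) \in Z_s$, where $v \in s$, let $\beta(\tau)$ be the point of $B_s$ corresponding
to $\alpha'(\tau) \in B_{\chi(s)}$. By Lemma \ref{lem:short} this makes sense. The definitions for two simplices $s,t$ agree
on the overlap, as both coincide there with the definition for $s \cap t$. So $\beta$ is a path in $\Sigma$ with $q\beta=\alpha$.

The set $\Sigma$ contracts to $p_v$ along geodesics. Hence $q$ has a lift $\wt q:\Sigma \to \wt Z$ with
$\wt q\beta=\wt\alpha$. By the definition of $\dev$, the composition $\dev \circ\, \wt q$ is the restriction of the isometry
$\rho(\gamma)$ of $B_Y$, where $\gamma$ represents $\wt q(p_v)$. So the endpoints $x',y'$ of $\beta$ satisfy
$d(x',y')=d(\dev x,\dev y)$.

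Choose simplices $s,t$ containing $v$ with $x' \in B_s$ and $y' \in B_t$, and let $b$ be the point of $B_{s \cap t}$ nearest to
$x'$. By Lemma \ref{lem:angle}, $d(x',b) \le \kappa\,d(x',y')$, and so $d(b,y') \le (\kappa+1)d(x',y')$. The segments $[x',b]$
and $[b,y']$ lie in $B_s$ and $B_t$ respectively. Their images under $\wt q$ form a path from $x$ to $y$ of length at most
$\lambda\,d(x',y')$. This proves \eqref{eq:local}.

{\bf Step 3: conclusion.} By \eqref{eq:local}, Lemma \ref{lem:local} applies to the image under $\dev$ of any geodesic segment.
Therefore
$$d(x,y)/\lambda' \le d(\dev x,\dev y) \le d(x,y) ~\mbox{ for all } x,y \in \wt Z.$$
So the orbit map $g \mapsto \rho_Y(g)p_o$ is injective, and by the \v Svarc--Milnor lemma it is a quasiisometric embedding. Thus
$\rho_Y$ is faithful with convex cocompact image, and $G(Y)$ is hyperbolic.

Let $M$ be the $\cO[1/2]$-span of the vectors $e_v$ in $V_Y$. For each simplex $s$ the Gram determinant of
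$\{e_v \mid v \in s\}$ is $-1$, $-2(1+\sqrt2)$ or $-2(3+2\sqrt2)$, so it is a unit of $\cO[1/2]$. Hence
$M=(M \cap V_s) \oplus (M \cap V_s^\perp)$, and the bases $\{e_i\}$ and $\{n_i\}$ of $V$ have the same $\cO[1/2]$-span. Since
$\Gamma=\Gamma(3)$, it follows that every value $g$ of $\rho$ satisfies $(g-1)M \subseteq 3M$. By Minkowski's lemma, applied to
the free $\Z[1/2]$-module $M$, the group $G(Y)$ is torsion-free.

Finally, if $\rho_Y(g)$ is unipotent then $d(p_o,\rho_Y(g^n)p_o)=O(\log n)$. As cyclic subgroups of $G(Y)$ are undistorted, $g$
has finite order, and so $g=1$.
\end{proof}

A subcomplex $A \subseteq Y$ is {\it full} if it contains every simplex of $Y$ whose vertices all lie in $A$.

\begin{lemma}\label{lem:sub} Let $A$ be a connected subcomplex of a coloured complex $Y$, containing the base vertex.

{\rm (a)} The map $G(A) \to G(Y)$ is injective and its image is quasiconvex.

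{\rm (b)} If $A$ is full, then $G(Y)*_{G(A)}G(Y) \cong G(Y \cup_A Y)$, and $G(A)$ is malnormal and separable in $G(Y)$.
\end{lemma}

\begin{proof} The composition of $G(A) \to G(Y)$ with $\rho_Y$ is $\rho_A$. So (a) follows from Theorem \ref{thm:convex}
applied to $A$.

If $A$ is full, then two copies of $Y$ glued along $A$ form a coloured complex $Y \cup_A Y$, and
$Z(Y \cup_A Y)=Z(Y) \cup_{Z(A)} Z(Y)$. This gives the stated isomorphism. By Theorem \ref{thm:convex} the double is linear,
so $G(A)$ is separable by Lemma \ref{lem:double}(b).

Suppose that $g \in G(Y) \setminus G(A)$ and that $a \ne 1$ and $g^{-1}ag$ both lie in $G(A)$. Let $g_1,g_2$ be the two copies
of $g$ in the double. Then $g_1g_2^{-1}$ commutes with $a$. The double is torsion-free and hyperbolic, so a positive power of
$g_1g_2^{-1}$ is a power of $a$. This contradicts the normal form theorem for amalgams. Hence $G(A)$ is malnormal.
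\end{proof}

\section{Sections over the profinite completion}\label{sec:split}
Since simplices are contractible, there is a continuous map $Z(Y) \to Y$ sending each piece $Z_s$ into the simplex $s$. The
pieces are connected, so the induced homomorphism
$$\pi:G(Y) \to \pi_1(Y,o)$$
is surjective. For an edge loop $w=\epsilon_1\cdots\epsilon_l$ at $o$, let $P(w) \subseteq G(Y)$ be the set of classes of
loops $\gamma_1\cdots\gamma_l$, where each $\gamma_n$ is a path in $Z_{\epsilon_n}$ from the initial vertex of
$\epsilon_n$ to the terminal one. The map $\pi$ sends all of $P(w)$ to the class of $w$.

\begin{lemma}\label{lem:section} There is a homomorphism $\omega:\pi_1(Y,o) \to \wh{G(Y)}$ such that, for every edge loop $w$ at
$o$, the element $\omega(w)$ lies in the closure of $P(w)$.
\end{lemma}

\begin{proof} For each vertex $v$ choose a path $\eta_v$ in $Z(Y)$ from $z_o$ to $z_v$, with $\eta_o$ constant. A path $\gamma$
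from $z_u$ to $z_v$ then defines the element $\eta_u\gamma\eta_v^{-1}$ of $G(Y)$.

Let $\epsilon$ be an edge of $Y$, oriented from colour $i$ to colour $j>i$. By Remark \ref{rem:paths}, the paths in
$Z_\epsilon$ joining its endpoints give a map $\theta_\epsilon:\Delta_{ij}a_{ij} \to G(Y)$. It has the form
$ga_{ij} \mapsto \theta(g)\theta_\epsilon(a_{ij})$, where $\theta$ is a homomorphism on $\Delta_{ij}$. The subgroup $\Delta_{ij}$
has finite index in $S_{ij}$, so its closure in $\wh S_{ij}$ is its profinite completion. Therefore $\theta_\epsilon$ extends to a
continuous map from the closure of $\Delta_{ij}a_{ij}$ in $\wh S_{ij}$ to $\wh{G(Y)}$. This closure contains $f_{ij}$, because
$f_{ij} \equiv a_{ij} \pmod m$. Define
$$\omega(\epsilon)=\theta_\epsilon(f_{ij}), \qquad \omega(\epsilon^{-1})=\omega(\epsilon)^{-1}.$$

Now let $s$ be a triangle of $Y$ with edges $\epsilon_{01},\epsilon_{12},\epsilon_{02}$. In the same way, the paths in $Z_s$ give
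maps $\theta_{ij}:\Delta a_{ij} \to G(Y)$ for $i<j$. They extend the maps $\theta_{\epsilon_{ij}}$ and satisfy
$$\theta_{01}(g)\,\theta_{12}(g')=\theta_{02}(gg').$$
Each $\theta_{ij}$ extends continuously to the closure of $\Delta a_{ij}$ in $\wh\Gamma$. By continuity, the extensions still
satisfy this identity, and $\theta_{ij}$ sends the image of $f_{ij}$ to $\omega(\epsilon_{ij})$. So Lemma \ref{lem:galois}(i) gives
$$\omega(\epsilon_{01})\,\omega(\epsilon_{12})=\omega(\epsilon_{02}).$$
Consequently $\omega(\epsilon_1\cdots\epsilon_l)=\omega(\epsilon_1)\cdots\omega(\epsilon_l)$ is a well defined homomorphism on
$\pi_1(Y,o)$. Each factor is a limit of elements defined by paths along the corresponding edge, and the paths $\eta_v$ cancel
in the product. Thus $\omega(w)$ is a limit of elements of $P(w)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:split} and Corollary \ref{cor:torsion}] Triangulate the presentation complex of $Q$,
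let $Y$ be the barycentric subdivision, and put $G=G(Y)$. The group $G$ and the map $\pi:G \to Q$ are computable by Remark
\ref{rem:comput}, and Theorem \ref{thm:convex} gives the required properties of $G$. The homomorphism $\omega$ extends to a continuous
homomorphism $\wh\omega:\wh Q \to \wh G$. Since $\pi$ maps $P(w)$ to the class of $w$, the composition $\wh\pi\circ\wh\omega$ is the identity on the image
of $Q$, and hence on $\wh Q$. If $Q$ is residually finite, this shows that $\omega$ is injective.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:coset}] Let $Y$ be the barycentric subdivision of a triangle and let $Y_1$ be its
boundary, a hexagon. Take $o \in Y_1$. The vertex $o$ and the opposite vertex divide $Y_1$ into two arcs $A$ and $A'$, both full
in $Y$. By Lemma \ref{lem:sub}, the subgroups $G(A)$ and $G(A')$ are separable, malnormal and quasiconvex in $G(Y)$.

Let $w$ be the loop which goes out along $A$ and returns along $A'$, and take $x \in P(w)$. Then
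$P(w) \subseteq G(A)xG(A')$. As $w$ is contractible in $Y$, we have $\omega(w)=1$, so the closure of $G(A)xG(A')$ contains $1$. On
the other hand, this double coset lies in the subgroup $G(Y_1)$, and the map $G(Y_1) \to \pi_1(Y_1) \cong \Z$ sends all of it to a
generator. So it does not contain $1$. We may therefore take $H=G(A)$ and $H'=xG(A')x^{-1}$.
\end{proof}

\section{Undecidable residual properties}\label{sec:undec}
Let $Y$ be a coloured complex, let $Y_1 \subseteq Y$ be a connected subgraph containing $o$, and let $w$ be an edge loop in $Y_1$
at $o$. Regard $w$ as a simplicial map $I_w \to Y_1$ from a subdivided segment. Give $I_w$ the induced colouring and take its
initial vertex as base vertex. We define $H_w$ to be the image of $G(I_w)$ in $G(Y)$. By Remark \ref{rem:comput}, generators of
$H_w$ can be computed from $Y$ and $w$.

\begin{lemma}\label{lem:switch} {\rm (a)} Suppose that $w$ is non-trivial in $\pi_1(Y_1)$ but trivial in every finite quotient of
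$\pi_1(Y)$. Then $H_w$ is not separable in $G(Y)$, and $G(Y)*_{H_w}G(Y)$ is not residually finite.

{\rm (b)} Suppose that in some finite connected cover $Y'$ of $Y$ the loop $w$ lifts to an embedding of $I_w$ onto a full
subcomplex. Then $G(Y)*_{H_w}G(Y)$ is linear over $\C$, and $H_w$ is separable in $G(Y)$.
\end{lemma}

\begin{proof} (a) Take $x \in P(w)$. Every element of $P(w)$ is represented by the image of a path joining the two ends of $Z(I_w)$, so
$P(w) \subseteq H_wx$. The homomorphism $\omega$ takes values in a profinite group, and hence $\omega(w)=1$. By Lemma
\ref{lem:section}, $x^{-1}$ lies in the closure of $H_w$. But $H_w$ and $x$ lie in the subgroup $G(Y_1)$ of $G(Y)$, and the map
$G(Y_1) \to \pi_1(Y_1)$ kills $H_w$ and does not kill $x$. So $x^{-1} \notin H_w$, and $H_w$ is not separable. The assertion about
the double follows from Lemma \ref{lem:double}(b).

(b) Give $Y'$ the induced colouring. Then $Z(Y') \to Z(Y)$ is the pullback of the covering $Y' \to Y$, so $G_0=G(Y')$ is a finite
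index subgroup of $G(Y)$. It contains $H_w=G(I_w)$. By Lemma \ref{lem:sub}(b),
$$G_0*_{H_w}G_0 \cong G(Y' \cup_{I_w} Y').$$
Theorem \ref{thm:convex} shows that the assumptions of Lemma \ref{lem:linear} are satisfied. Hence $G(Y)*_{H_w}G(Y)$ is linear, and
$H_w$ is separable by Lemma \ref{lem:double}(b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rf}] Let $Q_0$ be the group from Lemma \ref{lem:slob}, and let $W_1,W_2,\dots$ be a recursive
list of all non-empty reduced words in its generators. Given $n$, add to the presentation of $Q_0$ a new generator $y$ and the relation
$y=W_n$. Triangulate the resulting presentation complex so that the circle labelled by $y$ is a subcomplex, and let $Y$ be the
barycentric subdivision. Then $\pi_1(Y) \cong Q_0$, and the circle becomes a full subcomplex $Y_1$ with $l \ge 3$ edges. Let $w$ be
the loop going once around it, so that $w$ represents $W_n$. Put
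$$D_n=G(Y)*_{H_w}G(Y).$$
By Remark \ref{rem:comput}, a finite presentation of $D_n$ is computable from $n$.

The space $Z(Y_1)$ is obtained from $Z(I_w)$ by identifying two points, so $G(Y_1) \cong G(I_w)*\Z$. Being a free factor, $H_w$ is
malnormal and quasiconvex in $G(Y_1)$. By Lemma \ref{lem:sub}, $G(Y_1)$ is malnormal and quasiconvex in $G(Y)$. Hence so is $H_w$,
and $D_n$ is torsion-free and hyperbolic by Lemma \ref{lem:double}(a).

If $W_n$ is trivial in every finite quotient of $Q_0$, then $D_n$ is not residually finite by Lemma \ref{lem:switch}(a).

Otherwise, take a finite quotient in which $W_n$ is non-trivial, and let $Y'$ be the corresponding regular cover of $Y$. The preimage of
$Y_1$ is a full subcomplex of $Y'$, and each of its components is a circle with at least $2l$ edges. A lift of $w$ is an arc with $l$
edges in one of these circles, so it is embedded and full. By Lemma \ref{lem:switch}(b), $D_n$ is linear, and hence residually
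finite.

Thus $D_n$ is residually finite if and only if $W_n$ is non-trivial in some finite quotient of $Q_0$. Lemma \ref{lem:slob} completes the
proof.
\end{proof}

For the second theorem the complex must be independent of $n$, so the loop $w$ can no longer be embedded. Two extra generators will
ensure that it embeds in a suitable cover.

\begin{proof}[Proof of Theorem \ref{thm:sep}] Let $Q=Q_0 \times \Z^2$, where $\Z^2$ has basis $a,b$. Choose a finite presentation of $Q$
whose generators are $a$, $b$ and one letter $[x]$, representing $xa$, for each generator or inverse generator $x$ of $Q_0$. Let $Y$ be
the barycentric subdivision of a triangulation of the presentation complex in which the bouquet of generating circles is a
subcomplex. This bouquet becomes a full subcomplex $Y_1$ of $Y$. Put $G=G(Y)$; by Theorem \ref{thm:convex} it is torsion-free,
hyperbolic and linear.

For $W_n=x_1\cdots x_l$, let $w$ be the edge loop in $Y_1$ which spells the word
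$$U_n=[x_1]\cdots[x_l]\,b\,a^{-l}\,b^{-1},$$
and put $H_n=H_w$. The word $U_n$ represents $W_n$ in $Q$. Its image in $\Z^2$ traces the boundary of an $l \times 1$ rectangle. So the
only two prefixes of $U_n$ with the same image in $\Z^2$ are the empty word and $U_n$ itself.

The word $U_n$ is reduced, so its prefixes are distinct in some finite quotient of the free group $\pi_1(Y_1)$. In the corresponding cover
$Y_1'$ of $Y_1$, the loop $w$ lifts to an embedded arc. By Lemma \ref{lem:sub}(a), $H_n$ is quasiconvex in $G(Y_1')$. This group has finite
index in $G(Y_1)$, which is quasiconvex in $G$. Therefore $H_n$ is quasiconvex in $G$.

If $W_n$ is trivial in every finite quotient of $Q_0$, then $H_n$ is not separable by Lemma \ref{lem:switch}(a). Otherwise all prefixes
of $U_n$ are distinct in some finite quotient of $Q$, and $w$ lifts to an embedded arc in the corresponding cover $Y'$ of $Y$. This arc is
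full. Indeed, a simplex of $Y'$ spanned by vertices of the arc lies over $Y_1$. Each edge over $Y_1$ has an endpoint in the interior of a
lift of a generating circle, and if the arc contains this endpoint then it contains the whole lift. So $H_n$ is separable by Lemma
\ref{lem:switch}(b). The theorem now follows from Lemma \ref{lem:slob}.
\end{proof}

\end{document}
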